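\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bZ}{\mathbf{Z}}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\df}{df}

\begin{document}

\title[Stationary fields with small entropy doubling]{Stationary fields with small entropy doubling. Group shifts and absolute constants.}
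\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study independent stationary random fields on $\Z^r$, with values in an arbitrary countable group, whose product has almost the same entropy per site as the factors. We prove that such fields are close, in the entropic Ruzsa distance, to the Haar measure of a group shift. The estimate is linear, its leading constant is optimal, and no constant depends on the group or on $r$. As applications we obtain a Freiman-type theorem for subshifts and a sharp bound, uniform in $p$, for the growth of entropy under convolution of $\times p$-invariant measures on the circle. For abelian groups of bounded exponent we remove the smallness assumption.
\end{abstract}

\maketitle

\section{Introduction}

Let $X,Y$ be independent random variables of finite entropy with values in a countable group $A$. Their entropic Ruzsa distance
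\begin{equation}\label{ruzsa}
d(X,Y)=H(XY^{-1})-\tfrac12H(X)-\tfrac12H(Y)
\end{equation}
vanishes exactly when $X$ and $Y$ are uniformly distributed on left cosets of one finite subgroup. Two stable forms of this fact are known. We write $U_N$ for a uniform element of a finite subgroup $N$.

1) If $d(X,Y)$ is below an absolute constant, then $d(X,U_N)\le 12\,d(X,Y)$ for some $N$. This entropy version of Freiman's $3/2$ theorem is due to Green, Manners and Tao \cite[Proposition 1.3]{GMT}. They state it for abelian groups and remark that commutativity is not needed.

2) If $A$ is abelian of exponent $m$, then $d(X,U_N)\le Cm^3d(X,Y)$ for some $N$, however large $d(X,Y)$ is. This is Marton's conjecture, proved by Gowers, Green, Manners and Tao \cite{GGMT1}, \cite{GGMT2}.

Now let $X=(X_v)$ and $Y=(Y_v)$, $v\in\Z^r$, be independent stationary fields with values in $A$. We multiply them coordinatewise and define $d(X,Y)$ by \eqref{ruzsa}, with the entropy per site $h$ in place of $H$. The role of finite subgroups passes to \emph{group shifts}, that is, compact shift-invariant subgroups $K\subset A^{\Z^r}$. We denote by $U_K$ the field distributed according to the Haar measure of $K$.

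\begin{problem}\label{problem}
Assume that $d(X,Y)$ is small. Are $X$ and $Y$ close to $U_K$ for some group shift $K$? Can the estimate be made independent of $A$?
\end{problem}

We have not seen the problem stated in this generality, but particular cases have a long history. For $A=\Z/2\Z$ and $r=1$ the answer is contained in the inequality of Shamai and Wyner \cite{SW}. Lindenstrauss, Meiri and Peres \cite{LMP} proved that convolution increases the entropy of $\times p$-invariant measures on the circle, with estimates depending on $p$. Hochman's inverse theorem \cite{Hoch} describes, scale by scale, the measures on the line whose entropy grows little under convolution. For recent results on a single random variable in a non-commutative or compact group see \cite{Bl} and \cite{GKSW}.

The restrictions of $X$ and $Y$ to a large cube $Q$ are at distance about $|Q|\,d(X,Y)$, so statement 1) does not apply to them. In fact, no argument which ignores stationarity can succeed.

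\begin{example}\label{gauss}
Let $A=\Z$ and $r=1$. Let the $X_v$ be independent, with $X_v$ a discrete Gaussian of large variance if $L$ divides $v$, and $X_v=0$ otherwise. As the variance grows, the distance per site between two copies of $X$ tends to $(\log2)/(2L)$, which is as small as we like. The entropy per site tends to infinity, while $\Z^n$ has no non-trivial finite subgroups.

If we make $X$ stationary by a random shift, the example disappears. Two independent copies then occupy different residue classes with probability $1-1/L$, and their distance is large.
\end{example}

We show that stationarity rules out every such obstruction, in every group. The main result of the paper is the following.

\begin{theorem}\label{main}
There are absolute constants $\eps_0>0$ and $C$ with the following property. Let $A$ be a countable group and let $X,Y$ be stationary $A$-valued fields on $\Z^r$ with $H(X_0),H(Y_0)<\infty$. If $\eps=d(X,Y)\le\eps_0$, then there is a group shift $K\subset A^{\Z^r}$ such that
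$$
\eps\ \le\ d(X,U_K)+d(Y,U_K)\ \le\ \Bigl(1+\frac{C}{\log(1/\eps)}\Bigr)\eps .
$$
For $\eps=0$ the right-hand side is understood to be zero.
\end{theorem}

No ergodicity is assumed. The left inequality is the triangle inequality and holds for every $K$. The quantity $h(XX')-h(X)$, where $X'$ is an independent copy of $X$, is covered by taking $Y=X'^{-1}$. Example \ref{gauss} with $L=1$ shows that $\eps_0\le\frac12\log2$.

\begin{example}
The error term has the right order. Let $A=\Z/2\Z$ and let $X,Y$ be i.i.d.\ fields with $\mathbb P(X_0=1)=\mathbb P(Y_0=1)=t\to0$. A group shift close to $X$ has zero entropy, and then $d(X,U_K)+d(Y,U_K)=H(X_0)$. On the other hand, $\eps=H(X_0)-(2\log2+o(1))t$. The ratio is $1+(2\log2+o(1))/\log(1/\eps)$.
\end{example}

We give two complements to Theorem \ref{main}.

{\bf Measures on the circle.} There is an absolute $c>0$ such that
$$
h(\mu*\mu)\ge h(\mu)+c\min\{1,\ h(\mu),\ \log p-h(\mu)\}
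$$
for every $p\ge2$ and every $\times p$-invariant measure $\mu$ (Theorem \ref{circle}). This is a sharp form, uniform in $p$, of the convolution theorem of \cite{LMP} for equal factors.

{\bf Large doubling.} For finite abelian $A$ of exponent $m$, statement 2) holds for stationary fields, with a group shift in place of $N$ (Theorem \ref{marton}).

The proof of Theorem \ref{main} replaces $X$ by a nearby field whose doubling is half as large, and iterates. This scheme, and the idea of conditioning a variable on its sum with an independent copy, come from \cite{GGMT1}. Our use of conditionally independent copies is a variant of Tao's entropic Balog--Szemer\'edi--Gowers argument \cite{Tao}. Conditioning on the past is used in \cite{SW} and \cite{LMP}. The new point is that independent stationary fields have their defects at different sites. This takes over the role played by torsion in \cite{GGMT1}, \cite{GGMT2}, and we arrange the decrement so that it needs no commutativity. The limit of the iteration is identified by an entropy form of Kronecker's rationality criterion.

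Section 2 collects the facts about entropy and group shifts that we need. In Section 3 we prove the decrement. In Section 4 we construct the limiting group shift, prove Theorem \ref{main} and apply it to subshifts. Section 5 deals with the circle and Section 6 with large doubling.

\section{Preliminaries}

\subsection{Entropy of fields}
Logarithms are natural. The class of fields we work with has to be closed under conditioning.

\begin{definition}
Let $\Z^r$, $r\ge0$, act on a standard probability space, preserving the measure. A \emph{field} $\X=(X\,|\,\E)$ consists of an equivariant map $X$ into $A^{\Z^r}$ with $H(X_0)<\infty$ and an invariant $\sigma$-algebra $\E$, called the \emph{environment}. Its entropy is
$$
h(\X)=h(X\,|\,\E)=\lim_Q\frac{H(X_Q\,|\,\E)}{|Q|},
$$
where $Q$ runs over growing cubes. For $r=0$ a field is a random variable together with a $\sigma$-algebra, and $h$ is the conditional Shannon entropy.
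\end{definition}

We use the standard properties of the relative Kolmogorov--Sinai entropy $h(\mathcal F\,|\,\E)$ of invariant $\sigma$-algebras (see \cite{Conze}, \cite{Glasner}, \cite{WZ}). It increases with $\mathcal F$, is continuous along increasing sequences of $\mathcal F$, decreases as $\E$ grows, and is additive for conditionally independent factors. It satisfies the chain rule
$$
h(\mathcal F,\mathcal F'\,|\,\E)=h(\mathcal F\,|\,\E)+h(\mathcal F'\,|\,\mathcal F,\E),
$$
and hence it is submodular. Moreover,
\begin{equation}\label{past}
h(X\,|\,\E)=H(X_0\,|\,X^-,\E).
\end{equation}
Here $X^-$ is the restriction of $X$ to the lexicographic past of $0$, the last coordinate being the most significant. Formula \eqref{past} says that the zero-dimensional field $\X^\circ=(X_0\,|\,X^-,\E)$ has the same entropy as $\X$.

Let $r\ge1$ and let $I\subset\Z$ be finite. We regard the restriction $X_I$ of $X$ to $\Z^{r-1}\times I$ as a field on $\Z^{r-1}$ with values in the group $A^I$. The restriction to $\Z^{r-1}\times(-\infty,m)$ is denoted by $X_{<m}$. Set $\X^{[n]}=(X_{[0,n)}\,|\,X_{<0},\E)$. By \eqref{past} and the chain rule,
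\begin{equation}\label{slab}
h(\X^{[n]})=nh(\X),\qquad h(X_{[0,n)}\,|\,\E)=nh(\X)+o(n).
\end{equation}

\subsection{Ruzsa distance}
In a product such as $\X\Y^{-1}$, \emph{each bold letter stands for a new independent copy} of the corresponding system, and the environment of the product is generated by all the environments. We set
$$
d(\X,\Y)=h(\X\Y^{-1})-\tfrac12h(\X)-\tfrac12h(\Y).
$$
This is symmetric. Conditioning on one factor gives $h(\X\Y^{-1})\ge\max\{h(\X),h(\Y)\}$, so
\begin{equation}\label{lip}
|h(\X)-h(\Y)|\le2d(\X,\Y).
\end{equation}
For independent $X,Y,Z$ the pair $(XY^{-1},YZ^{-1})$ determines $XZ^{-1}$, and given $(X,Z)$ it determines $Y$. Hence
\begin{equation}\label{tri}
h(\X\bZ^{-1})+h(\Y)\le h(\X\Y^{-1})+h(\Y\bZ^{-1}),
\end{equation}
which is the triangle inequality for $d$. In particular, $d(\X,\X)\le2d(\X,\Y)$.

A homomorphism $\pi$ of the alphabet does not increase $d$. Indeed, omitting environments,
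$$
h(XY^{-1})-h(\pi(XY^{-1}))\ge h(XY^{-1}\,|\,\pi X,\pi Y)\ge\tfrac12h(X\,|\,\pi X)+\tfrac12h(Y\,|\,\pi Y).
$$
Finally, the past of $XY^{-1}$ is a function of the pasts of $X$ and $Y$. Therefore
\begin{equation}\label{pred}
h(\X^\circ(\Y^\circ)^{-1})\le h(\X\Y^{-1}),\qquad d(\X^{[n]},\Y^{[n]})\le n\,d(\X,\Y).
\end{equation}

\subsection{Group shifts}
For $r=0$ a group shift is simply a finite subgroup. For a group shift $K$ let
$$
K^+=\{k_0:\ k\in K,\ k^-\equiv1\}.
$$
Given its past, $(U_K)_0$ is uniform on a coset of this finite group. Thus
\begin{equation}\label{int}
h(K):=h(U_K)=\log|K^+|.
\end{equation}
Define the \emph{excess} and the \emph{deficiency} of $\X$ with respect to $K$ by
$$
\ex(\X,K)=h(XK\,|\,\E),\qquad \df(\X,K)=h(K)-h(X\,|\,XK,\E),
$$
where $XK$ is the random left coset. Given $XK$ and $X^-$, the value $X_0$ lies in a known left coset of $K^+$, so $\df\ge0$. Given $XK$, the field $XU_K$ is uniform on $XK$, so $h(\X U_K)=h(K)+\ex$. Consequently,
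\begin{equation}\label{exdf}
h(\X)=h(K)+\ex-\df,\qquad d(\X,U_K)=\frac{\ex+\df}2=\ex+\frac{h(K)-h(\X)}2 .
\end{equation}
Given $U_KK'$, the field $U_K$ is uniform on a coset of $K\cap K'$. Hence $2d(U_K,U_{K'})=h(K)+h(K')-2h(K\cap K')$, and \eqref{int} gives a gap:
\begin{equation}\label{gap}
d(U_K,U_{K'})=0\quad\text{or}\quad d(U_K,U_{K'})\ge\tfrac12\log2 .
\end{equation}

We also need the defect in the triangle inequality through $U_K$. Let $\X,\Y$ be independent, let $\E$ be their joint environment, and put $R=XY^{-1}$. Since $XK=R\cdot YK$, expanding $h(R,XK,YK\,|\,\E)$ in two ways and using \eqref{exdf} gives
\begin{equation}\label{defect}
d(\X,\Y)=d(\X,U_K)+d(\Y,U_K)-\Delta_1-\Delta_2,
\end{equation}
where
$$
\Delta_1=h(K)-h(R\,|\,XK,YK,\E),\qquad \Delta_2=h(XK\,|\,R,\E).
$$

\section{Reduction of the doubling}

\subsection{Preliminary one-site estimates}
In this subsection $r=0$. The first two lemmas show that $\Delta_1$ and $\Delta_2$ are of lower order.

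\begin{lemma}\label{deflemma}
Let $K=N$ be a finite subgroup. Let $t$ be the mean $\ell^1$-distance between the law of $Y$, given $YN$ and its environment, and the uniform law on $YN$. Then
$$
\Delta_1\le3t\,\df(\X,N)\le5\df(\X,N)\sqrt{\df(\Y,N)}.
$$
\end{lemma}

\begin{proof}
First let $V,V'$ be independent $N$-valued variables with densities $1+u$ and $1+u'$ with respect to the uniform probability measure. Put $\psi(s)=(1+s)\log(1+s)-s$. Then $D(V):=\log|N|-H(V)=\int\psi(u)$. We claim that
\begin{equation}\label{conv}
D(VV'^{-1})\le3\|u'\|_1D(V).
\end{equation}
If $\|u'\|_1>1$, this follows from $D(VV'^{-1})\le D(V)$. Otherwise, note that $VV'^{-1}$ has density $1+w$, where $w(z)=\int u(zy)u'(y)\,dy$. The function $\Psi(s)=\psi(|s|)$ is convex, $\Psi(0)=0$, and $\Psi\le\psi\le3\Psi$ on $[-1,\infty)$. The last bound holds because $\frac38s^2\le\psi(s)\le\psi(-s)\le s^2$ for $0\le s\le1$. By Jensen's inequality,
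$$
\Psi(w(z))\le\int\Psi(u(zy))\,|u'(y)|\,dy .
$$
Integrating in $z$ gives \eqref{conv}.

Now condition on both environments and both cosets. Then $X=xV$ and $Y=yV'$ with known $x,y$, and $R=xVV'^{-1}y^{-1}$. The random numbers $D(V)$ and $\|u'\|_1$ are independent, with means $\df(\X,N)$ and $t$. This proves the first inequality. The Pinsker and Jensen inequalities give $t\le\sqrt{2\df(\Y,N)}$.
\end{proof}

\begin{lemma}\label{exlemma}
Let $V,V'$ be independent countably-valued variables, and assume that $V=\theta(R,V')$ for some random element $R$ and some map $\theta$.
\begin{itemize}
\item[1)] For any points $v,v'$ put $\delta=\mathbb P(V\ne v)$ and $\delta'=\mathbb P(V'\ne v')$. Then
$$
H(V\,|\,R)\le2(\delta+\delta')+\delta'H(V).
$$
\item[2)] If the pairs $(V,\E)$ and $(V',\E')$ are independent and $H(V\,|\,\E)+H(V'\,|\,\E')\le s$ with $0<s<1$, then
$$
H(V\,|\,R,\E,\E')\le\frac{6s}{\log(1/s)}.
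$$
\end{itemize}
\end{lemma}

\begin{proof}
1) Let $\zeta$ be the indicator of $\{V\ne v,\ V'\ne v'\}$. Then $H(\zeta)\le2\sqrt{\delta\delta'}\le\delta+\delta'$. If $\zeta=0$, then $V$ is one of the points $v$ and $\theta(R,v')$. These two points differ only if $(V,V')\ne(v,v')$. So the event $\zeta=0$ contributes at most $(\delta+\delta')\log2$ to $H(V\,|\,R,\zeta)$. The event $\zeta=1$ contributes at most $\delta\delta'H(V\,|\,V\ne v)\le\delta'H(V)$.

2) Let $a,a'$ be the entropies of the conditional laws of $V,V'$. They are independent random numbers. Apply 1) conditionally, with the most probable values as $v,v'$. Then $\delta\le a$ and $\delta\log(1/\delta)\le a$, and likewise for $\delta'$. On the event $\{a,a'\le\sqrt s\}$ we get the bound
$$
\frac{4(a+a')}{\log(1/s)}+a\sqrt s .
$$
Off this event we use the trivial bound $\min\{a,a'\}\le a1_{\{a'>\sqrt s\}}+a'1_{\{a>\sqrt s\}}$. By independence and Markov's inequality its mean is at most $s^{3/2}$. It remains to note that $\sqrt s\,\log(1/s)\le1$.
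\end{proof}

The next lemma is a conditional version of \cite[Proposition 1.3]{GMT}. We include a proof because we need arbitrary groups and infinite supports.

\begin{lemma}\label{local}
There is an absolute $\eps_1>0$ such that, if $d(\X,\X)=\eps\le\eps_1$, then $d(\X,U_N)\le3\eps$ for some finite subgroup $N$.
\end{lemma}

\begin{proof}
The number $d(\X,\X)$ is the mean distance between two independent samples of the conditional law of $X$. So one of these laws, say $\mu$, satisfies $d(\X,\mu)\le\eps$, and then $d(\mu,\mu)\le2\eps$. It suffices to find $N$ with $d(\mu,U_N)\le d(\mu,\mu)$.

Let $X,X'$ now be independent with law $\mu$. Let $\nu$ be the law of $XX'^{-1}$ and $\mu g$ the law of $Xg$. Then $d(\mu,\mu)=\sum_x\mu(x)D_{\rm KL}(\mu x^{-1}\|\nu)$. By the Pinsker and Markov inequalities the set
$$
S=\{x:\ \|\mu x^{-1}-\nu\|_1\le1/20\}
$$
satisfies $\mu(S)\ge1-40\sqrt\eps>3/4$.

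The function $|g|=\|\mu g-\mu\|_1$ is symmetric and subadditive, and $|g|\le1/10$ on $S^{-1}S$. If $|g|\le1$ and $\mu(F)>3/4$, then $\mathbb P(X\in F,\ Xg\in F)>0$, so $g\in F^{-1}F$. Taking $F=S$, we see that
$$
N=\{g:|g|\le1\}=\{g:|g|\le1/10\},
$$
so $N$ is a subgroup. Taking $F$ finite, we see that $N$ is finite. Moreover, $S$ lies in one left coset $x_0N$, so $\delta=1-\mu(x_0N)\le40\sqrt\eps$.

Write $\ex,\df$ for the excess and deficiency of $\mu$ with respect to $N$. In Lemma \ref{deflemma} we have $t=\|\mu-\mu*U_N\|_1\le1/10$, so $\Delta_1\le\frac12\df$. Lemma \ref{exlemma}, applied to $XN$ and $X'N$, gives $\Delta_2\le4\delta+\delta\ex$. Since $\ex\ge\delta\log(1/\delta)$, this is at most $\frac12\ex$ when $\eps_1$ is small. By \eqref{defect},
$$
d(\mu,\mu)=\ex+\df-\Delta_1-\Delta_2\ge\tfrac12(\ex+\df)=d(\mu,U_N).\qedhere
$$
\end{proof}

\subsection{Decrement theorem}
We return to arbitrary $r$. The main result of the section is the following.

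\begin{theorem}\label{decrement}
There is an absolute $\eps_2>0$ such that, if $d(\X,\X)=\eps\le\eps_2$, then some field $\W$ satisfies
$$
d(\W,\W)\le\eps/2,\qquad d(\X,\W)\le2^{56}\eps .
$$
\end{theorem}

Take independent copies $(X^i\,|\,\E^i)$ of $\X$ and define
$$
\X_k=\bigl(X^1\,\big|\,X^i(X^j)^{-1},\ \E^i;\ i,j\le k\bigr),\qquad J(k)=h(\X_k).
$$
Thus $\X_k$ is $\X$ with a larger environment. Conditioning $\X_a$ on its ratio with an independent $\X_b$ produces $\X_{a+b}$. So the chain rule gives
\begin{equation}\label{J}
h(\X_a\X_b^{-1})=J(a)+J(b)-J(a+b).
\end{equation}
In particular, $J(k)-J(k+1)=h(\X_k\X^{-1})-h(\X)$. This is non-negative, does not increase with $k$, and equals $\eps$ for $k=1$. Hence $J$ is convex and
\begin{equation}\label{Jbounds}
J(k)\ge J(1)-(k-1)\eps,\qquad d(\X_k,\X_k)\le k\eps,\qquad d(\X_k,\X)\le\tfrac{k+1}2\eps .
\end{equation}

The following lemma says that a small second difference of $J$ produces a field of small doubling. It holds without any smallness assumption.

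\begin{lemma}\label{smoothing}
Let $\Y=\X_k$ and $\eta(k)=J(k)-2J(2k)+J(3k)$. There is a field $\W$ with
$$
d(\W,\W)\le7\eta(k),\qquad d(\W,\Y)\le\tfrac12d(\Y,\Y)+\tfrac52\eta(k).
$$
\end{lemma}

\begin{proof}
Let $(Y_1\,|\,\E_1)$ and $(Y_2\,|\,\E_2)$ be independent copies of $\Y$. Put $T=Y_1Y_2^{-1}$, and let $\mathcal T$ be generated by $T,\E_1,\E_2$. Then $\V=(Y_1\,|\,\mathcal T)$ is the field $\X_{2k}$. Write $\ell=h(\Y\Y^{-1})$ and $\eta=\eta(k)$. By \eqref{J},
$$
h(\Y\V^{-1})=\ell-\eta .
$$
Let $(Y_1',Y_2')$ be a copy of $(Y_1,Y_2)$ which is conditionally independent of it given $\mathcal T$. Since $Y_1=TY_2$ and $Y_1'=TY_2'$, we can define
$$
S=Y_1^{-1}Y_1'=Y_2^{-1}Y_2',\qquad \bS=(S\,|\,\mathcal T,Y_1').
$$
We claim that for any fields $\bP,\bQ$
\begin{equation}\label{key}
h(\bP\bS\bQ^{-1})\le\ell+g(\bP)+g(\bQ),\qquad g(\bP):=2h(\bP\Y^{-1})-h(\bP\V^{-1})-\ell .
\end{equation}

Take $P,Q$ independent of each other and of the variables above. In this paragraph all entropies are conditioned on $\E_1$, $\E_2$ and the environments of $P$ and $Q$. Put
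$$
R=PSQ^{-1},\qquad B_i=PY_i^{-1},\qquad B_i'=Y_i'Q^{-1}.
$$
Then $R=B_1B_1'=B_2B_2'$ and $T=B_1^{-1}B_2$. Hence
$$
h(R,B_i)=h(B_i,B_i')\le h(\bP\Y^{-1})+h(\bQ\Y^{-1}),\qquad i=1,2 .
$$
The triples $(R,B_1,B_2)$ and $(T,B_1,B_1')$ determine each other, and $B_1,B_1'$ are independent given $T$ and the environments. So
$$
h(R,B_1,B_2)=\ell+h(\bP\V^{-1})+h(\bQ\V^{-1}).
$$
By submodularity,
$$
h(R)\le h(R,B_1)+h(R,B_2)-h(R,B_1,B_2)\le\ell+g(\bP)+g(\bQ).
$$
Conditioning further on $T$ and $Y_1'$ proves \eqref{key}.

Now set $\W=\Y\bS$. The factor $Y_1'$ belongs to the environment and is conditionally independent of $Y_1$ given $\mathcal T$. Therefore
$$
h(\W)=h(\Y\V^{-1})=\ell-\eta .
$$
We have $g(\Y)=\eta$, so \eqref{key} with $\bP=\bQ=\Y$ gives $h(\W\Y^{-1})\le\ell+2\eta$. This is the second assertion of the lemma. Since $h(\W\V^{-1})\ge h(\W)$, it also gives
$$
g(\W)\le2(\ell+2\eta)-(\ell-\eta)-\ell=5\eta .
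$$
Apply \eqref{key} once more, with $\bP=\Y$ and $\bQ=\W$. We get $h(\W\W^{-1})\le\ell+6\eta$, and hence $d(\W,\W)\le7\eta$.
\end{proof}

It remains to find $k$ for which $\eta(k)$ is small. This is where stationarity enters.

\begin{proof}[Proof of Theorem \ref{decrement}]
By \eqref{pred} we have $d(\X^\circ,\X^\circ)\le\eps$. Lemma \ref{local} gives a finite subgroup $N$ with
$$
\ex(\X^\circ,N)+\df(\X^\circ,N)\le6\eps .
$$
In particular, $\log|N|\ge J(1)-6\eps$. Enlarging the environment does not increase the excess, so by \eqref{exdf} and \eqref{Jbounds}
$$
\df(\X_k^\circ,N)=\log|N|+\ex(\X_k^\circ,N)-J(k)\le\df(\X^\circ,N)+(k-1)\eps\le(k+5)\eps .
$$
Put $\ell(k)=h(\X_k\X_k^{-1})=2J(k)-J(2k)$. By \eqref{pred} and Lemma \ref{deflemma},
$$
\ell(k)\ge\log|N|-5\bigl((k+5)\eps\bigr)^{3/2}.
$$
Since $\ell(1)=J(1)+\eps$, we get $\ell(1)-\ell(2^{56})\le8\eps$ if $\eps_2$ is small enough. On the other hand, by the convexity of $J$,
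$$
\ell(k)-\ell(2k)-2\eta(k)=J(2k)-2J(3k)+J(4k)\ge0 .
$$
Summing over $k=1,2,4,\dots,2^{55}$, we find one such $k$ with $\eta(k)\le\eps/14$. The field $\W$ from Lemma \ref{smoothing} satisfies $d(\W,\W)\le\eps/2$. By \eqref{Jbounds},
$$
d(\X,\W)\le\bigl(k+\tfrac12\bigr)\eps+\tfrac52\eta(k)\le2^{56}\eps .\qedhere
$$
\end{proof}

Iterating the theorem from $\W_0=\X$, we obtain fields $\W_j$ such that
\begin{equation}\label{cauchy}
d(\W_j,\W_i)\le\sigma_j\quad\text{for all } i\ge j,
\end{equation}
with $\sigma_j=2^{57-j}d(\X,\X)$.

\section{Existence of the limiting group shift}

\subsection{Limits of Cauchy sequences}

\begin{proposition}\label{complete}
Let the fields $\W_j=(W_j\,|\,\E_j)$ satisfy \eqref{cauchy} for some numbers $\sigma_j\to0$. Then there is a group shift $K$ with $d(\W_j,U_K)\le\sigma_j$ for all $j$.
\end{proposition}

\begin{proof}
By the triangle inequality it suffices to find $K$ with $d(\W_j,U_K)\to0$. We use induction on $r$. For $r=0$, Lemma \ref{local} gives subgroups $N_j$ with $d(\W_j,U_{N_j})\to0$. By \eqref{gap} they are eventually at distance zero from each other, and we are done. Let $r\ge1$.

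{\bf Step 1. Limits of slabs.} By \eqref{pred} and the induction hypothesis there are group shifts $G_n$ on $\Z^{r-1}$, with alphabet $A^{[0,n)}$, such that
$$
d(\W_j^{[n]},U_{G_n})\le n\sigma_j .
$$
Let $I\subset[m,m+n)$. Projection does not increase $d$. So by stationarity the field $(W_{j,I}\,|\,W_{j,<m},\E_j)$ is within $n\sigma_j$ of the Haar measure on the projection of $G_n$ to $I-m$.

Consider any conditional entropy or mutual information of finitely many layers of $W_j$, given $\E_j$, a half-space $W_{j,<m}$ and finitely many other layers. By \eqref{lip} and the chain rule it converges, as $j\to\infty$, to the corresponding quantity for $U_{G_n}$. We denote these limits by $\bar h$ and $\bar I$ and omit $j$ and $\E_j$; below, $W_b$ inside $\bar h$ or $\bar I$ means the layer $b$. The limits are translation invariant and obey the usual entropy inequalities. Put $\rho=\lim_jh(\W_j)$. For $a\ge1$, $b\ge0$ and $M,L\ge1$ put
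\begin{align*}
\beta(a,b)&=\bar h(W_b\,|\,W_{<-a},W_{[0,b)})-\bar h(W_b\,|\,W_{\le-a},W_{[0,b)})\ge0,\\
\phi(M,L)&=\sum_{a=1}^M\sum_{b=0}^{L-1}\beta(a,b)=\bar h(W_{[0,L)}\,|\,W_{<-M})-L\rho .
\end{align*}
For $U=U_{G_n}$, the number $h(U_I\,|\,U_{I'})$ is the entropy of the group shift $\{g_I:\ g\in G_n,\ g_{I'}\equiv1\}$. These groups decrease as $I'$ grows. By \eqref{int}, each $\beta(a,b)$ is therefore the logarithm of an integer.

{\bf Step 2. Only finitely many $\beta(a,b)$ are non-zero.} By Step 1, \eqref{lip} and \eqref{slab}, for each fixed $j$
$$
\phi(n,n)+n\rho\le h(W_{j,[0,n)}\,|\,\E_j)+4n\sigma_j=nh(\W_j)+4n\sigma_j+o(n).
$$
Hence $\phi(n,n)=o(n)$.

Suppose that $\beta(a,b)>0$, and put $n=a+b$. For $1\le a'\le a$, translation by $a'-a$ gives
$$
\sum_{b'<n}\beta(a',b')=\bar I(W_{-a'};W_{[0,n)}\,|\,W_{<-a'})\ge\bar I(W_{-a};W_{[0,b]}\,|\,W_{<-a})\ge\beta(a,b).
$$
For $0\le b'\le b$, translation by $b-b'$ gives
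\begin{align*}
\sum_{a'\le n}\beta(a',b')&=\bar h(W_{b'}\,|\,W_{<-n},W_{[0,b')})-\rho\\
&\ge\bar h(W_b\,|\,W_{<-a},W_{[0,b)})-\rho\ge\beta(a,b).
\end{align*}
Since $\beta(a,b)\ge\log2$, it follows that
$$
\phi(n,n)\ge\max\{a,b+1\}\log2\ge\tfrac n2\log2 .
$$
This is impossible for large $n$. So we can fix $M\ge1$ and $\Phi<\infty$ such that $\beta(a,b)=0$ for $a>M$, and $\phi\le\Phi$ everywhere.

{\bf Step 3. Construction of $K$.} Fix $L\ge1$. For $m\ge0$ the fields
$$
\bZ_j^m=(W_{j,[0,L)}\,|\,W_{j,<-M-m},\E_j)
$$
converge, as $j\to\infty$, to the Haar measure of a group shift $B_m$. Its entropy $L\rho+\phi(M,L)$ does not depend on $m$. Put $B=B_0$. We have
$$
\ex(\bZ_j^0,B_m)\le\ex(\bZ_j^m,B_m)\to0,\qquad h(\bZ_j^0)\to h(B_m).
$$
By \eqref{exdf}, $d(\bZ_j^0,U_{B_m})\to0$. Hence $d(U_B,U_{B_m})=0$, and
\begin{equation}\label{exB}
\lim_{j\to\infty}\ex(\bZ_j^m,B)=0\quad\text{for every } m\ge0 .
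\end{equation}

Define a group shift on $\Z^r$ by
$$
K_L=\{k:\ k_{[m,m+L)}\in B\text{ for all }m\in\Z\}.
$$
For $n$ divisible by $L$, let $K_L^n$ be the group shift on the slab $[0,n)$ defined by the same conditions for $0\le m\le n-L$. Since $h(B)\le L\rho+\Phi$,
$$
h(K_L)\le\rho+\Phi/L,\qquad h(K_L^n)\le n(\rho+\Phi/L).
$$
Consider the fields $\Y_j=(W_{j,[0,n)}\,|\,W_{j,<-M},\E_j)$. They satisfy $h(\Y_j)\ge nh(\W_j)$ and $d(\Y_j,\Y_i)\le(n+M)\sigma_j$ for $i\ge j$. The coset $W_{i,[0,n)}K_L^n$ carries the same information as the cosets $W_{i,[m,m+L)}B$, $0\le m\le n-L$. So \eqref{exB} gives $\ex(\Y_i,K_L^n)\to0$, and by \eqref{exdf}
$$
\limsup_{i\to\infty}d(\Y_i,U_{K_L^n})\le\frac{n\Phi}{2L}.
$$
The triangle inequality now yields, for every $j$,
$$
\ex(\Y_j,K_L^n)\le2d(\Y_j,U_{K_L^n})\le2(n+M)\sigma_j+n\Phi/L .
$$

Fix $j$ and let $n\to\infty$. Removing $W_{j,<-M}$ from the environment increases the excess by at most $h(W_{j,[0,n)}\,|\,\E_j)-h(\Y_j)$, which is $o(n)$ by \eqref{slab}. The factor $W_jK_L$ is generated by the translates of $W_{j,[0,L)}B$. So its entropy is at most the $\Z^{r-1}$-entropy of $n-L+1$ consecutive translates, divided by $n-L+1$. We obtain
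$$
\ex(\W_j,K_L)\le2\sigma_j+\Phi/L,
$$
and by \eqref{exdf}
$$
\limsup_{j\to\infty}d(\W_j,U_{K_L})\le\frac{3\Phi}{2L}.
$$
By \eqref{gap}, all $U_{K_L}$ with $L$ large are at distance zero from each other. The left-hand side is therefore the same for all large $L$, and so it is zero.
\end{proof}

\subsection{The sharp constant}

\begin{proof}[Proof of Theorem \ref{main}]
We have $d(X,X)\le2\eps$. Theorem \ref{decrement} and Proposition \ref{complete} give a group shift $K$ with $d(X,U_K)\le2^{58}\eps$. Hence $d(Y,U_K)\le(2^{58}+1)\eps$. This settles the case $\eps=0$. For $\eps>0$, the two excesses and the two deficiencies add up to at most $s=2^{61}\eps$. We may assume that $s\le\sqrt\eps<1$. By \eqref{defect} it remains to bound $\Delta_1$ and $\Delta_2$.

Put $\X=(X\,|\,XK)$ and $\Y=(Y\,|\,YK)$. The field $\X^\circ$ has zero excess with respect to $K^+$, and $\df(\X^\circ,K^+)=\df(X,K)$ by \eqref{int}. The same holds for $\Y^\circ$. By \eqref{pred} and Lemma \ref{deflemma},
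$$
\Delta_1=\log|K^+|-h(\X\Y^{-1})\le5s^{3/2}.
$$

For a cube $Q$ let $K_Q$ be the projection of $K$ to $A^Q$. Consider the countably-valued stationary fields
$$
V_v=X_{v+Q}K_Q,\qquad V'_v=Y_{v+Q}K_Q .
$$
As $Q$ grows, the fields $V$ generate the factor $XK$, so $\Delta_2=\sup_Qh(V\,|\,R)$. Since $V_v=R_{v+Q}V_v'$, formula \eqref{past} gives
$$
h(V\,|\,R)=H(V_0\,|\,R,V^-,V'^-).
$$
The pairs $(V_0,V^-)$ and $(V_0',V'^-)$ are independent, and
$$
H(V_0\,|\,V^-)+H(V_0'\,|\,V'^-)\le\ex(X,K)+\ex(Y,K)\le s .
$$
By Lemma \ref{exlemma}, $\Delta_2\le6s/\log(1/s)$. Thus $\Delta_1+\Delta_2\le C\eps/\log(1/\eps)$.
\end{proof}

By \eqref{gap}, the group shift $K$ is unique up to distance zero. The theorem also has a purely topological consequence.

\begin{corollary}
Let $A$ be a finite group and let $S\subset A^{\Z^r}$ be a non-empty subshift with
$$
h_{\rm top}(SS^{-1})\le h_{\rm top}(S)+\eps,
$$
where $\eps$ is below an absolute constant. Then there is a group shift $K$ with
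$$
|h(K)-h_{\rm top}(S)|\le2\eps,\qquad h_{\rm top}(SK)\le h(K)+3\eps .
$$
In particular, the patterns of $S$ on a large cube $Q$ are covered by $\exp((3\eps+o(1))|Q|)$ left cosets of $K_Q$.
\end{corollary}

\begin{proof}
Let $X$ be a field of maximal entropy on $S$. Then $d(X,X)\le\eps$, and Theorem \ref{main} gives $K$ with $d(X,U_K)\le\eps$. The first estimate follows from \eqref{lip}.

Every stationary field $Z$ on $SK$ lifts to a stationary pair $(Y,k)\in S\times K$ with $Z=Yk$. Then $h(Z)\le h(ZU_K)=h(YU_K)$. By \eqref{tri}, for independent $X$, $Y$ and $U_K$,
$$
h(YU_K)\le h(YX^{-1})-h(X)+h(XU_K)\le\eps+h(K)+\ex(X,K)\le h(K)+3\eps .
$$
It remains to apply the variational principle.
\end{proof}

\section{Application: invariant measures on the circle}

Let $p\ge2$ be an integer. In this section $h(\mu)$ is the entropy of a probability measure on $\T=\mathbb R/\Z$ which is invariant under $x\mapsto px$.

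\begin{theorem}\label{circle}
There is an absolute constant $c>0$ such that, for every $p$ and all $\times p$-invariant measures $\mu,\nu$,
$$
h(\mu*\nu)-\tfrac12h(\mu)-\tfrac12h(\nu)\ge c\min\{1,\ h(\mu),\ \log p-h(\mu)\}.
$$
\end{theorem}

\begin{proof}
Now call a field a pair $\X=(x\,|\,\E)$, where $x$ is a $\T$-valued function on an invertible measure-preserving system $(\Omega,\tau)$ with $x\circ\tau=px$, and $\E$ is an invariant $\sigma$-algebra. Its entropy is the relative entropy of the factor generated by $x$, that is, of the process of base $p$ digits. Fields are added in $\T$. Invariant measures give fields through their natural extensions.

Let $\X^{[n]}$ be the truncation of $x$ to its first $n$ digits, with the environment generated by $p^nx$ and $\E$. It takes values in the cyclic group $p^{-n}\Z/\Z$ and differs from $x$ by a function of its environment. Hence $h(\X^{[n]})=nh(\X)$ and
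$$
h(\X^{[n]}-\Y^{[n]})=H(x-y\,|\,p^nx,p^ny,\E)\le nh(\X-\Y),
$$
where $\E$ is the joint environment. So \eqref{past} and \eqref{pred} hold with $\X^\circ=\X^{[1]}$. Apart from the chain rule and the general entropy inequalities, these are the only properties of fields used in the proof of Theorem \ref{decrement}. That theorem therefore holds in the present setting.

Let $\eps$ be the left-hand side of the inequality to be proved, and let $\X,\Y$ correspond to $\mu,\nu$. Then $d(\X,\X)\le2d(\X,-\Y)=2\eps$. We may assume that $2\eps\le\eps_2$. We obtain fields $\W_j=(w_j\,|\,\E_j)$ with $\W_0=\X$ which satisfy \eqref{cauchy} for $\sigma_j=2^{58-j}\eps$. Put $\rho=\lim_jh(\W_j)$. By \eqref{lip}, $|h(\mu)-\rho|\le2^{59}\eps$. It suffices to show that $\rho\in\{0,\log p\}$.

Proposition \ref{complete} for $r=0$ gives subgroups $N_n\subset p^{-n}\Z/\Z$ with $d(\W_j^{[n]},U_{N_n})\le n\sigma_j$. In particular, $\log|N_n|=n\rho$. Assume that $\rho>0$ and put $m=\lfloor n\rho/\log p\rfloor$. Let $\lambda$ be the law of $w_j$ given $p^nw_j$ and $\E_j$. Then
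$$
\mathbb E\,D_{\rm KL}(\lambda\,\|\,\lambda*U_{N_n})=\df(\W_j^{[n]},N_n)\le2n\sigma_j .
$$
Each coset of $N_n$ consists of at least $p^m$ equally spaced points. So $\lambda*U_{N_n}$ gives mass at most $2p^{-m}$ to each half-open interval of length $p^{-m}$. By the data processing inequality, the entropy of the first $m$ digits of $w_j$, given $\E_j$, is at least
$$
m\log p-\log2-2n\sigma_j .
$$
This entropy equals $mh(\W_j)+o(m)$. Letting $n\to\infty$, we get
$$
h(\W_j)\ge\log p-\frac{2\sigma_j\log p}{\rho}.
$$
Letting $j\to\infty$ gives $\rho=\log p$.
\end{proof}

Let $S\subset\T$ be a non-empty closed $\times p$-invariant set. By \cite[Proposition III.1]{Fur}, its Hausdorff dimension equals $h_{\rm top}(S)/\log p$. Applying Theorem \ref{circle} to a measure of maximal entropy on $S$, we get the following.

\begin{corollary}
$\dim(S+S)\ge\dim S+c\min\{\dim S,\ 1-\dim S,\ 1/\log p\}$.
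\end{corollary}

\begin{remark}
None of the three terms in Theorem \ref{circle} can be improved by more than a constant factor. One always has $h(\mu*\mu)-h(\mu)\le\min\{h(\mu),\log p-h(\mu)\}$. If the digits are independent and uniform on $\{0,\dots,b-1\}$, then $h(\mu*\mu)-h(\mu)\le\log2$. The theorem does not contain the summability criterion of \cite{LMP} for convolutions of different measures of small entropy.
\end{remark}

\section{Large doubling in abelian groups of bounded exponent}

Example \ref{gauss} shows that the smallness assumption in Theorem \ref{main} cannot be dropped in general. For abelian groups of bounded exponent it can. We use the following result, \cite[Theorem 1.3]{GGMT2}: for random variables $\xi,\xi'$ in a finite abelian group of exponent $m$ there is a subgroup $N$ with $d(\xi,U_N)\le Cm^3d(\xi,\xi')$, where $C$ is absolute. Our task is to glue the subgroups obtained on different cubes into one group shift.

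\begin{theorem}\label{marton}
Let $A$ be a finite abelian group of exponent $m$. For all stationary $A$-valued fields $X,Y$ on $\Z^r$ there is a group shift $K$ with
$$
d(X,U_K)\le Cm^3d(X,Y).
$$
\end{theorem}

\begin{proof}
For an open subgroup $N$ of $G=A^{\Z^r}$ put
$$
\Psi(N)=H(X+N)-\tfrac12\log[G:N],
$$
where $X+N$ is the random coset. The entropy term is submodular and the index term is modular, so
$$
\Psi(N\cap N')+\Psi(N+N')\le\Psi(N)+\Psi(N').
$$
For a finite $F\subset\Z^r$ let $\mathcal N_F$ be the family of subgroups which contain all configurations vanishing on $F$. The projection $N\mapsto N_F$ identifies $\mathcal N_F$ with the family of subgroups of $A^F$. For $N\in\mathcal N_F$, the difference $d(X_F,U_{N_F})-\Psi(N)$ does not depend on $N$.

As in the construction of the Harder--Narasimhan filtration, submodularity singles out a canonical minimizer. The minimizers of $\Psi$ on $\mathcal N_F$ are closed under intersection; let $N(F)$ be the smallest one. If $F\subset F'$, then $N(F)+N(F')\in\mathcal N_F$, and hence
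$$
\Psi(N(F)\cap N(F'))\le\Psi(N(F')).
$$
So $N(F')\subset N(F)$. By stationarity, $K=\bigcap_FN(F)$ is a group shift.

Fix a cube $E$. By compactness, $N(E')_E=K_E$ for some finite $E'\supset E$. Tile a large cube $Q$ by translates $v+E$. All but $o(|Q|)$ of the tiles satisfy $v+E'\subset Q$, and on these tiles $N(Q)$ and $K$ have the same projection. Therefore
$$
\log|N(Q)_Q|\le\frac{|Q|}{|E|}\log|K_E|+o(|Q|).
$$
Now $K_Q\subset N(Q)_Q$, and $|E|^{-1}\log|K_E|\to h(K)$ as $E$ grows. So the index of $K_Q$ in $N(Q)_Q$ is $\exp(o(|Q|))$. The triangle inequality and the choice of $N(Q)$ give
$$
d(X_Q,U_{K_Q})\le\min_{N\le A^Q}d(X_Q,U_N)+o(|Q|)\le Cm^3d(X_Q,Y_Q)+o(|Q|).
$$
Divide by $|Q|$ and pass to the limit.
\end{proof}

\begin{remark}
We have made no attempt to optimize $\eps_0$ in Theorem \ref{main}. We do not know whether a linear estimate holds for all distances below any fixed number less than $\frac12\log2$. We also do not know whether the theorem extends, with absolute constants, to hyperbolic automorphisms of tori.
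\end{remark}

\end{document}
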